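\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\FZ}{\mathbb{Z}}
\newcommand{\FQ}{\mathbb{Q}}
\newcommand{\FR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Ent}{\operatorname{Ent}}

\newtheorem{thm}{Theorem}[section]
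\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Limit laws for partial zeta values]{An analogue of Vardi's limit law for partial zeta values of totally real orders in higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study how the partial zeta values $\zeta(A,1-k)$ of a totally real order of degree $n\ge3$ are distributed as $A$ runs over the narrow class group. These rational numbers are sums of generalized Dedekind sums in dimension $n$. We treat orders $\FZ+q\sO_F$ of large prime conductor whose regulator has the least possible order of magnitude, under a splitting condition of Linnik's type and a mild condition on ramification. Unless it vanishes identically, $\zeta(A,0)$ divided by the narrow regulator tends in distribution to the Cauchy law of scale $1/(2\pi^{n-1})$. At $s=1-k$ the limit is an explicit stable law of index $1/k$. No average over the field or the conductor is taken. The laws come from a Poisson law for the small norms along a whole compact torus orbit. Hecke operators control only short pieces of the orbit, and we prove the independence of the pieces by an entropy argument using small prime ideals. Explicit families satisfying all the hypotheses are given in every degree.
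\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Dedekind sums and partial zeta values}
For coprime integers $a$ and $c>0$, the Dedekind sum is
$$
s(a,c)=\sum_{j=1}^{c-1}\Big(\Big\{\frac jc\Big\}-\frac12\Big)\Big(\Big\{\frac{aj}c\Big\}-\frac12\Big).
$$
One of its main uses is the evaluation of zeta functions. Let $\sO$ be an order in a totally real field of degree $n$, and let $E^+$ be its group of totally positive units. The partial zeta function of a narrow class $A$ of invertible ideals is
$$
\zeta(A,s)=N(\fm)^s\sum_{x\in\fm/E^+,\ x\text{ totally positive}}N(x)^{-s},\qquad \fm\in A^{-1}.
$$
It has a meromorphic continuation, with rational values at $s=0,-1,-2,\ldots$ by the theorem of Klingen and Siegel. If $n=2$ and a generator of $E^+$ acts on a basis of $\fm$ by $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c>0$, Meyer's formula (\cite{Meyer}) reads
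$$
\pm\,\zeta(A,0)=\frac{a+d}{12c}-s(a,c)-\frac14 .
$$

\subsection{Distribution in degree two}
There are two basic theorems on the distribution of Dedekind sums, both due to Vardi. The first is the equidistribution of their fractional parts (\cite{Vardi1}). The second concerns their size: on average over $a$ and $c$, the numbers $s(a,c)/\log c$ follow the Cauchy law of scale $1/(2\pi)$ (\cite{Vardi2}). El-Baz, Str\"ombergsson and Wu have recently removed the average over $c$ (\cite{ESW}).

For real quadratic orders the corresponding result is that of Sarnak and Mozzochi (\cite{Sarnak}, \cite{Mozzochi}). Let $R^+$ be the regulator of $E^+$. If one averages over all classes of all orders with $R^+\le x$ and lets $x\to\infty$, then $\zeta(A,0)/R^+$ follows the Cauchy law of scale $1/(2\pi)$.

\subsection{Totally real fields of higher degree}
In degree $n$, Shintani's cone decomposition (\cite{Shintani}) writes $\zeta(A,1-k)$ in terms of generalized Dedekind sums in dimension $n$. The number $2^n\zeta(A,0)$ is the value at $0$ of a Shimizu $L$-function, and hence the signature defect of a Hilbert modular cusp (\cite{ADS}). With these zeta values as their aim, Chae, Jun and Lee (\cite{CJL}) constructed a Rademacher function in dimension $n$ and proved an analogue of Vardi's first theorem for generalized Dedekind sums.

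Our subject is the analogue of the second theorem, for the zeta values themselves. We are not aware of an earlier result of this kind in a degree $n\ge3$. The value $\zeta(A,1-k)$ is governed by the few deepest excursions into the cusp of a compact orbit of the diagonal group in $\SL_n(\FR)/\SL_n(\FZ)$. These orbits are known to equidistribute in degree $3$ (\cite{ELMV}) and, by recent work, in larger prime degrees (\cite{OAI}). Such theorems concern one fixed test function. We need the joint law of events of vanishing probability at several points of an orbit, and the points can be as far apart as the diameter of the orbit.

\subsection{Main result}
Let $F$ be totally real of degree $n\ge3$, with ring of integers $\sO_F$ and discriminant $D_F$. For a prime $q$ put
$$
\sO=\FZ+q\sO_F,\qquad D=q^{2n-2}D_F,\qquad E=\sO^\times,\qquad w=[E:E^+].
$$
Let $R$ be the regulator of $E$, so that $R^+=wR/2$. One always has $R\gg(\log q)^{n-1}$ (\S\ref{ss-units}), and we consider the orders for which this is the true size. Let $\sP_F$ be the set of primes $p$ such that $F$ embeds in $\FQ_p$.

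We call a sequence of pairs $(F,q)$, with $n$ fixed and $q\to\infty$, \emph{admissible} if the following hold for some constant $C\ge4$.
\begin{itemize}
\item[(H1)] $R\le C(\log q)^{n-1}$ and $D_F\le q^C$.
\item[(H2)] For no prime $p<q$ is $p\sO_F$ a proper power of an ideal.
\item[(H3)] $\sP_F$ has at least $(\log q)^{2n}$ elements in $[q^{1/C},q^{1/3}]$, and
$$
\lim_{y\to\infty}\ \liminf_{q\to\infty}\sum_{p\in\sP_F,\ p\le y}\frac1p=\infty .
$$
\end{itemize}
If $k$ is odd and $E$ contains a unit of norm $-1$, then $\zeta(A,1-k)=0$ for all $A$. In every other case we determine the limit law.

\begin{thm}\label{main}
Let $(F,q)$ run through an admissible sequence, and let $A$ be uniformly distributed in the narrow class group $\Cl^+(\sO)$. Let $\{\nu_j\}$ be a Poisson process on $\FR$ of intensity $\varrho=2^{n-2}/\zeta(n)$. Then, jointly for all $k\ge1$ such that $N(u)^k=1$ on $E$,
$$
\frac{\zeta(A,1-k)}{w\,R^k\,D^{(k-1)/2}}\ \longrightarrow\ \left(\frac{(k-1)!}{(2\pi i)^k}\right)^{n}\zeta(nk)\ \lim_{\lambda\to\infty}\sum_{|\nu_j|\le\lambda}\nu_j^{-k}
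$$
in distribution. The limit is a stable law of index $1/k$.
\end{thm}

\begin{cor}\label{cauchy}
If moreover all units of $\sO$ have norm $1$, then for every real $x$
$$
\frac{\#\{A\in\Cl^+(\sO)\ |\ 2\pi^{n-1}\zeta(A,0)\le xR^+\}}{\#\Cl^+(\sO)}\ \longrightarrow\ \frac12+\frac1\pi\arctan x .
$$
In particular the signature defect is nonzero for almost all classes.
\end{cor}

Putting $n=2$ in the scale $1/(2\pi^{n-1})$ gives the constant of Vardi, Sarnak and Mozzochi.

The hypotheses can be met unconditionally in every degree. For $a\in\{1,\ldots,q\}^n$ with distinct entries, let $F_a$ be the field generated by a root of
$$
f_a(x)=(x-qa_1)(x-qa_2)\cdots(x-qa_n)-1 .
$$
Let $\sA_q$ be the set of such $a$ for which $f_a$ is not a proper power modulo any prime $p<q$.

\begin{thm}\label{family}
Let $n\ge3$. For large primes $q$ we have $|\sA_q|\gg q^n$, and the fields $F_a$ are totally real of degree $n$. One can remove $o(q^n)$ elements from $\sA_q$ so that the following holds for every choice of $a=a(q)$ among the rest. The conclusion of Thm.~\ref{main} is valid for $(F_a,q)$ and all even $k$. If $n$ is even and $q\equiv3\pmod 4$, it is valid for all $k\ge1$, and so is that of Cor.~\ref{cauchy}.
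\end{thm}

The method does not reach maximal orders, nor orders with larger regulator. The conductor supplies equidistribution with a power saving, and the bound on $R$ keeps bounded the number of pieces into which we cut an orbit.

We now describe the proof. The functional equation expresses $\zeta(A,1-k)$ through the norms of the vectors in a random sublattice of index $q$ of a random ideal. We show that the small norms form a Poisson process (Thm.~\ref{poisson}). The passage from a Poisson process to a Cauchy law follows Dolgopyat and Fayad (\cite{DF}).

We cut the torus into boundedly many cells, each of diameter a small multiple of $\log q$. In one cell the spectral gap of Hecke operators lets us replace our lattice by a Haar random one. For Haar random lattices, Poisson approximation through multiple mixing is due to Bj\"orklund and Gorodnik (\cite{BG}), and \S\ref{sec-cell} adapts their approach. Hecke neighbors of compact orbits which remain fixed by the units were used by Solan and Yifrach (\cite{SY}).

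The difficulty is the independence of different cells, which takes two steps. The first concerns pairs. If many vectors of small norm are proportional modulo $q$, a single small integer matrix is responsible. Translating by prime ideals shows that this matrix is essentially a unit. The repulsion between small rational matrices used here is in the spirit of \cite{BL}.

The second step passes from pairs to all orders. We sort the vectors by the size of their smooth part. Under the action of the small prime ideals, the vectors with a large smooth part form a process of very small entropy. Such a process cannot predict the vectors of any one cell which have a much smaller smooth part. The idea is related to Pinsker's theorem (\cite{Pinsker}) and to Tao's entropy decrement argument (\cite{Tao}).

The plan is as follows. In \S\ref{sec-lattice} we translate the problem into one about lattices. Pairs of vectors are treated in \S\ref{sec-pairs} and a single cell in \S\ref{sec-cell}. The entropy argument is in \S\ref{sec-entropy}. We prove Thm.~\ref{main} in \S\ref{sec-dist} and Thm.~\ref{family} in \S\ref{sec-examples}. The appendix contains the inverse theorem used in \S\ref{sec-pairs}.

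\section*{Notations}
\begin{itemize}
\item $F$ is embedded in $\FR^n$ by its real places, and $N(x)=x_1\cdots x_n$.
\item $V=\{t\in\FR^n\ |\ \sum t_i=0\}$, with the sup norm and the measure $dt_1\cdots dt_{n-1}$.
\item A \emph{cube} is a half-open unit cube of $V\simeq\FR^{n-1}$ centered at an integer point.
\item $t(x)=\big(\log|x_i|-\frac1n\log|N(x)|\big)_i\in V$ : the \emph{position} of $x\in(\FR^\times)^n$.
\item $a_t=\operatorname{diag}(e^{t_1},\ldots,e^{t_n})$ and $\|x\|_t=\max_i e^{-t_i}|x_i|$ for $t\in V$.
\item $T=\log q$, $\ \Delta=q^\delta$, $\ H=\lceil q^{1/n}\Delta^2\rceil$. Here $\delta>0$ is fixed and small enough in terms of $n$ and $C$. The prime $q$ is always large.
\item Implied constants may depend on $n$, $C$, $\delta$ and other fixed data. Those in $\Delta^{O(1)}$ and $O(\delta T)$ do not depend on $\delta$.
\item $\Ent(Y)$ : the Shannon entropy of a discrete random variable $Y$.
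\item The \emph{$r$-th correlation measure} of a point process assigns to a set the expected number of ordered $r$-tuples of distinct points in it. Multiple points count as distinct.
\end{itemize}

\section{Partial zeta values and lattices}\label{sec-lattice}

In \S\S\ref{sec-lattice}--\ref{sec-dist}, the pair $(F,q)$ runs through an admissible sequence.

\subsection{Units and cells}\label{ss-units}

\begin{lem}\label{small}
An element $\alpha\in\sO$ with $|\alpha_i|<q/2$ for all $i$ lies in $\FZ$.
\end{lem}

\begin{proof}
Write $\alpha=m+q\beta$ with $m\in\FZ$ and $\beta\in\sO_F$. The conjugates of $\beta$ differ by less than $1$. If $\beta\notin\FZ$, the discriminant of its minimal polynomial would be a nonzero integer of absolute value less than $1$.
\end{proof}

Thus the nonzero vectors of the lattice $t(E)\subset V$ have length at least $T-\log2$. Its covolume is $R$. By Minkowski's theorems and (H1), we have $R\asymp T^{n-1}$, and $t(E)$ has a basis of vectors of length $O(T)$. Let $\sD$ be the half-open parallelepiped spanned by such a basis.

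Put $\kappa=1/(4n^2)$. We cut $\sD$ into $K$ congruent parallelepipeds $\sC_1,\ldots,\sC_K$ of diameter at most $\kappa T/4$, called \emph{cells}. The number $K$ depends only on $n$ and $C$. Each cell meets $(1+o(1))R/K$ cubes.

\subsection{Functional equation}
Suppose $N(u)^k=1$ on $E$. Let $L\subset\FR^n$ be the image under a positive diagonal matrix of an $E$-stable lattice in $F$. Put
$$
Z_k(L,s)=\sum_{0\ne\xi\in L/E}\sgn(N\xi)^k\left|\frac{N\xi}{\covol L}\right|^{-s}.
$$
This is unchanged when $L$ is multiplied by a positive diagonal matrix. We write $L^\vee$ for the dual lattice.

\begin{prop}\label{fe}
For $\fm\in A^{-1}$ we have
$$
\zeta(A,1-k)=w\,D^{(k-1)/2}\left(\frac{(k-1)!}{(2\pi i)^k}\right)^nZ_k(\fm^\vee,k).
$$
\end{prop}

\begin{proof}
For $e\in\{0,1\}^n$ let
$$
Z^e(L,s)=\sum_{0\ne x\in L/E^+}\prod_i\sgn(x_i)^{e_i}\left|\frac{Nx}{\covol L}\right|^{-s}.
$$
Then $\zeta(A,s)=2^{-n}D^{-s/2}\sum_eZ^e(\fm,s)$. We recall Hecke's functional equation, which follows from Poisson summation for any such $L$. With $\Gamma_\FR(s)=\pi^{-s/2}\Gamma(s/2)$, the function $\prod_i\Gamma_\FR(s+e_i)\,Z^e(L,s)$ is entire of finite order, except for simple poles at $0$ and $1$ when $e=0$. It is multiplied by $(\pm i)^{e_1+\cdots+e_n}$ under $(L,s)\mapsto(L^\vee,1-s)$.

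The factor $\Gamma_\FR(s+e_i)$ has a pole at $s=1-k$ when $e_i\not\equiv k\pmod2$. As $n\ge2$, it follows that $Z^e(\fm,1-k)=0$ unless all $e_i\equiv k\pmod2$. For this $e$ the functional equation gives
$$
Z^e(\fm,1-k)=\left(\frac{2\,(k-1)!}{(2\pi i)^k}\right)^nZ^e(\fm^\vee,k).
$$
The sign of $i$ is immaterial, since $N(-1)^k=1$ forces $nk$ to be even. Finally $Z^e=wZ_k$.
\end{proof}

\subsection{Random lattices}
Let $\sY$ be the set of lattices of covolume $1$ of the form $h\fb$, where $h$ is a positive diagonal matrix and $\fb$ is a fractional ideal of $\sO_F$. It is a disjoint union of tori, one for each narrow class of $F$. We give each torus its invariant measure, all with the same mass, so that $\sY$ is a probability space. Every $\Lambda\in\sY$ is an $\sO_F$-module.

\begin{defn}
From now on $\Lambda$ is a random element of $\sY$, and $L$ is uniformly distributed among the sublattices of index $q$ of $\Lambda$.
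\end{defn}

The group $E$ acts on $\Lambda/q\Lambda$ by scalars, so it preserves $L$. Let $\fa$ be a fractional ideal prime to $q$, and let $\fa L$ denote the sublattice of index $q$ of $\fa\Lambda$ which agrees with $L$ at $q$. Then
\begin{equation}\label{stationary}
N(\fa)^{-1/n}(\fa\Lambda,\fa L)\quad\text{has the same law as}\quad(\Lambda,L).
\end{equation}

\begin{lem}\label{model}
Let $A$ be uniform in $\Cl^+(\sO)$ and let $\fm\in A^{-1}$. Modulo positive diagonal matrices, the laws of $\fm^\vee$ and $L$ differ by $O(1/q)$ in total variation.
\end{lem}

\begin{proof}
Fix a fractional ideal $\fa$ of $\sO_F$. The invertible $\sO$-ideals $\fm$ with $\sO_F\fm=\fa$ are the lattices $\FZ v+q\fa$, where $v$ generates the $\sO_F$-module $\fa/q\fa$. They form a torsor under $(\sO_F/q)^\times/\FF_q^\times$. This group maps onto the kernel of the surjection $\Cl^+(\sO)\to\Cl^+(\sO_F)$. So a uniform class is obtained by choosing the narrow class of $\fa$ and then the line $\FF_qv$ uniformly.

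Under duality, the lines of $\fa/q\fa$ correspond to the sublattices of index $q$ of the ideal $(q\fa)^\vee$, whose narrow class is again uniform. The lines which do not generate $\fa/q\fa$ have proportion $O(1/q)$.
\end{proof}

\section{Reduction mod $q$ of vectors of small norm}\label{sec-pairs}

\subsection{Counting vectors}

\begin{lem}\label{noescape}
With probability $1-O(\Delta^{-1/2})$,
\begin{equation}\label{minnorm}
|N\xi|\ge\Delta^{-1}\quad\text{for all nonzero }\xi\in\Lambda .
\end{equation}
\end{lem}

\begin{proof}
If \eqref{minnorm} fails for $h\fb$, the ordinary class of $\fb^{-1}$ contains an integral ideal of norm less than $\sqrt{D_F}/\Delta$. Comparing $\zeta_F$ with $\zeta^n$, we see that there are $O(\sqrt{D_F}\,T^{n-1}/\Delta)$ such ideals. The regulator of $F$ is at most $R$. By the Brauer--Siegel theorem, the class number is therefore $\gg_\epsilon D_F^{1/2-\epsilon}/R$. Take $\epsilon=\delta/(4C)$.
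\end{proof}

Assume \eqref{minnorm}. For every $t\in V$, the first minimum of $\Lambda$ for $\|\cdot\|_t$ is at least $\Delta^{-1/n}$. Choose a reduced basis for this norm, and call it the \emph{basis at $t$}. Its vectors have norm $O(\Delta)$, and the coordinates of any $x\in\FR^n$ in it are $O(\Delta\|x\|_t)$.

Let $\sX$ be the set of primitive $\xi\in\Lambda$ with
$$
\xi_1>0,\qquad t(\xi)\in\sD,\qquad |N\xi|\le q\Delta,
$$
and put $\nu(\xi)=R\,N(\xi)/q$. The first two conditions select one vector from each $E$-orbit. If the position of $\xi\in\sX$ lies in the cube with center $t$, then the coordinates of $\xi$ in the basis at $t$ lie in $[-H,H]$.

A primitive vector of $L$ has the form $\xi$ or $q\xi$ with $\xi$ primitive in $\Lambda$, and $|N(q\xi)|>q\Delta$. So $\sX\cap L$ represents all orbits of primitive vectors of $L$ with $|N\xi|\le q\Delta$.

\begin{lem}\label{count}
Assume \eqref{minnorm}, and fix $\ell\ge1$. Let $\sV$ be a set of primitive classes of $\Lambda/\ell\Lambda$, forming a proportion $v$ of all of them. Let $\sC\subset\sD$ be convex and let $I\subset[-R\Delta,R\Delta]$ be an interval. The number of $\xi\in\sX$ with $t(\xi)\in\sC$, $\nu(\xi)\in I$ and class in $\sV$ is
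$$
q\,\varrho\,v\,|I|\,\frac{\vol\sC}{R}+O\big(q^{1-1/(2n)}\big).
$$
\end{lem}

\begin{proof}
On each orthant $dx=d|N|\,dt$. There are $2^{n-2}$ orthants with $x_1>0$ and a given sign of $N$. So the region has volume $2^{n-2}q|I|\vol(\sC)/R$. The primitive vectors with class in $\sV$ have density $v/\zeta(n)$. This gives the main term.

For the error, restrict to one orthant and to one of $O(R)$ cubes, and count the vectors with $|N\xi|\le X$, where $X\le q\Delta$. After applying $a_t^{-1}$, the region is the dilate by $X^{1/n}$ of a bounded set with uniformly Lipschitz parametrizable boundary. For $m$ prime to $\ell$, the number of vectors of $m\Lambda$ in a given class mod $\ell$ is thus given by the volume with error $\Delta^{O(1)}(1+X/m^n)^{1-1/n}$. Only $m\le(q\Delta^2)^{1/n}$ occur. M\"obius inversion gives a total error $R\Delta^{O(1)}q^{1-1/n}$.
\end{proof}

\subsection{Proportional pairs}
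Two vectors of $\sX$ which are proportional modulo $q\Lambda$ belong to the same sublattices $L$. We have to show that this is rare.

\begin{prop}\label{pairs}
With probability $1-o(1)$, the lattice $\Lambda$ satisfies \eqref{minnorm}, and only $O(R^2q/\Delta)$ pairs of distinct vectors of $\sX$ are proportional modulo $q\Lambda$.
\end{prop}

\begin{proof}
There are $O(R^2)=O(T^{2n-2})$ pairs of cubes meeting $\sD$. Fix one, with centers $t$ and $t'$, and put $s=t'-t$. We consider proportional pairs $\xi,\xi'$ with positions in these cubes.

Suppose first that $s$ is within $T/10$ of $t(E)$, and assume \eqref{minnorm}. For a suitable $u\in E$, both $\xi$ and $u\xi'$ have coordinates $O(q^{1/10}H)$ in the basis at $t$. They are still proportional mod $q$. Their $2\times2$ minors are $O(q^{1/5}H^2)=o(q)$, so they vanish. Hence $\xi=\pm u\xi'$, that is, $\xi=\xi'$.

Now suppose
\begin{equation}\label{far}
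\operatorname{dist}(s,t(E))>T/10 .
\end{equation}
Call a lattice \emph{resonant} if it is mapped into itself by a linear map $\Phi$ which acts modulo $q$ as a nonzero scalar and satisfies
$$
\|\Phi x\|_{t'}\le\Delta^{c}\|x\|_t\qquad(x\in\FR^n).
$$
Here $c=c(n)$ is chosen so that the following holds: if $\Lambda$ satisfies \eqref{minnorm} and our cubes give at least $q/\Delta$ proportional pairs, then $\Lambda$ is resonant. This is possible by Prop.~\ref{inverse}, applied to the change of coordinates from the basis at $t$ to the basis at $t'$. Note that $\det\Phi$ is a nonzero integer with $|\det\Phi|\le\Delta^{nc}$. By Lem.~\ref{noescape}, it remains to show that $\Lambda$ is resonant with probability $O(T^{-2n})$.

For each $p\in\sP_F\cap[q^{1/C},q^{1/3}]$ choose a prime ideal $\fp$ of norm $p$. We claim that \emph{if $\Lambda$ satisfies \eqref{minnorm}, then $\fp\Lambda$ is resonant for only $O(1)$ of these $\fp$}. Given the claim, we average over $\fp$ and use \eqref{stationary} and (H3). The probability of resonance is then $O(T^{-2n}+\Delta^{-1/2})$, as required.

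To prove the claim, choose a map $\Phi_\fp$ as above for each resonant $\fp\Lambda$. Then $p\Phi_\fp$ maps $\Lambda$ into itself and is a nonzero scalar mod $q$. Its matrix from the basis at $t$ to the basis at $t'$ has entries at most $q^{1/3}\Delta^{O(1)}$. Any two of these matrices are proportional mod $q$. By their size, they are proportional over $\FQ$.

Fix one of these primes $\fp_0$ and put $\Psi=p_0\Phi_{\fp_0}$. For any other, $\Psi=r\Phi_\fp$ with $r\in\FQ$. Both determinants are prime to $p$, because $p>\Delta^{nc}$. So $r$ is a $p$-adic unit, and $\Psi$ maps both $\Lambda$ and $\fp\Lambda$ into themselves. It acts on $\Lambda/\fp\Lambda\simeq\FF_p$ by a scalar. Hence
\begin{equation}\label{commutator}
(\Psi\theta-\theta\Psi)\Lambda\subset\fp\Lambda\qquad(\theta\in\sO_F).
\end{equation}
The ring $\sO_F$ has a basis of elements of size $q^{O(1)}$. Since $t,t'=O(T)$, the map $\Psi$ and the basis at $t$ also have size $q^{O(1)}$. If $\Psi$ does not commute with $\sO_F$, then \eqref{commutator} gives a nonzero $y\in\Lambda$ with $|Ny|\le q^{O(1)}$ which lies in all these $\fp\Lambda$. As $|Ny|\ge D_F^{-1/2}\prod p$ and $p\ge q^{1/C}$, there are only $O(1)$ of them.

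Finally we show that $\Psi$ cannot commute with $\sO_F$. If it did, $\Phi_{\fp_0}$ would be multiplication by some $\alpha\in\sO_F$. Being a nonzero scalar mod $q$, this $\alpha$ lies in $\sO$ and is prime to $q$. We have $\log|\alpha_i|\le s_i+c\delta T$ and $|N\alpha|\ge1$, so
\begin{equation}\label{alpha}
\log|\alpha_i|=s_i+O(\delta T).
\end{equation}
The torus $V/t(E)$ has volume $O(T^{n-1})$, and balls of radius $T/20$ embed in it. By the pigeonhole principle, $js$ is within $T/10$ of $t(E)$ for some $j\ge1$ bounded in terms of $n$ and $C$. Thus there is $u\in E$ such that all conjugates of $u\alpha^j$ are less than $q/2$ in absolute value. By Lem.~\ref{small}, $u\alpha^j=m\in\FZ$.

Let $p\mid m$. Then $j$ divides $e\operatorname{ord}_pm$ for every ramification index $e$ above $p$. These indices have no common factor by (H2), so $j\mid\operatorname{ord}_pm$. Therefore $\alpha=m'u'$ with $m'\in\FZ$ and $u'\in\sO_F^\times$. Since $m'$ is prime to $q$, the unit $u'$ is a scalar mod $q$ and lies in $E$. Also $1\le|m'|\le\Delta^c$. Now \eqref{alpha} gives $s=t(u')+O(\delta T)$, which contradicts \eqref{far}.
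\end{proof}

We call $\Lambda$ \emph{regular} if it has the two properties in Prop.~\ref{pairs}.

\begin{cor}\label{moments}
Condition on a regular $\Lambda$. The following hold uniformly in $\Lambda$.
\begin{enumerate}
\item Let $\mathcal Z$ be a set of pairs of distinct vectors of $\sX$. The expected number of pairs of $\mathcal Z$ in $L\times L$ is at most $|\mathcal Z|/q^2+o(1)$.
\item Let $\sV$ and $v$ be as in Lem.~\ref{count}. Let $\varphi$ be a real function on $[-R\Delta,R\Delta]$ whose supremum norm and total variation are $O(1)$. The sum of $\varphi(\nu(\xi))$ over the $\xi\in\sX\cap L$ with class in $\sV$ has mean $\varrho v\int\varphi+o(1)$ and variance at most $\varrho v\int\varphi^2+o(1)$.
\item With probability $1-o(1)$,
\begin{equation}\label{minL}
|N\xi|\ge q/R^2\quad\text{for all nonzero }\xi\in L .
\end{equation}
\end{enumerate}
\end{cor}

\begin{proof}
A vector of $\sX$ lies in $L$ with probability $\pi_1=(q^{n-1}-1)/(q^n-1)$. Two vectors which are not proportional mod $q$ both lie in $L$ with probability $\pi_2=(q^{n-2}-1)/(q^n-1)$. We have $\pi_1=q^{-1}+O(q^{-n})$, $\pi_2\le q^{-2}$ and $\pi_2-\pi_1^2=O(q^{-n})$. The proportional pairs contribute $O(R^2/\Delta)=o(1)$ to (1) and to the variance in (2). The other covariances add up to $O(q^{-n}|\sX|^2)=o(1)$, as $|\sX|\ll qR\Delta$ and $n\ge3$. Now (1) is clear, and (2) follows from Lem.~\ref{count} by partial summation. For (3), apply (2) to the indicator function of $[-1/R,1/R]$.
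\end{proof}

\section{Correlations in one cell}\label{sec-cell}

\subsection{Hecke operators and multiple mixing}
Fix $\ell\ge1$. Let $X_\ell$ be the space of lattices $\Lambda'\subset\FR^n$ of covolume $1$, together with a basis of $\Lambda'/\ell\Lambda'$. It is a finite union of copies of $\SL_n(\FR)/\Gamma(\ell)$. Let $\mu$ be the invariant probability measure on one of them. We use three known results.

\begin{itemize}
\item (Siegel \cite{Siegel}.) Fix a proportion $v$ of the primitive classes mod $\ell$. The $\mu$-mean number of primitive vectors in these classes lying in a set $U\subset\FR^n$ is $v\vol(U)/\zeta(n)$. The congruence condition is allowed because $\SL_n(\FZ/\ell\FZ)$ preserves $\mu$ and permutes the primitive classes transitively.
\item (Clozel, Oh and Ullmo \cite[Thm.~1.1]{COU}.) For $q\nmid\ell$, the averaging Hecke operator $\mathsf T$ of type $\operatorname{diag}(q,1,\ldots,1,q^{-1})$ has norm $O(q^{-1/2})$ on the functions of mean zero in $L^2(\mu)$.
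\item (Bj\"orklund, Einsiedler and Gorodnik \cite[Thm.~1.1]{BEG}.) For each $r\ge2$ there are $c_r>0$ and a Sobolev norm $\mathcal S$ such that, for smooth compactly supported $\psi_j$ and $t_j\in V$,
\begin{equation}\label{mixing}
\int\prod_{j=1}^r\psi_j\circ a_{t_j}^{-1}\,d\mu-\prod_{j=1}^r\int\psi_j\,d\mu\ \ll\ e^{-c_r\min_{i\ne j}|t_i-t_j|}\prod_{j=1}^r\mathcal S(\psi_j).
\end{equation}
\end{itemize}

A basis of $\Lambda/\ell\Lambda$ induces one of $L/\ell L$, so that $q^{-1/n}L$ becomes a point of $X_\ell$.

\begin{lem}\label{hecke}
Fix $\Lambda$ satisfying \eqref{minnorm}, a basis of $\Lambda/\ell\Lambda$, and $t_0\in V$. Let $g$ be independent of $L$ and uniform in the ball of radius $q^{-\kappa}$ about the identity of $\SL_n(\FR)$. Then the law of $q^{-1/n}ga_{t_0}^{-1}L$ is within $O(q^{-1/8})$, in total variation, of an invariant probability measure on $X_\ell$.
\end{lem}

\begin{proof}
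The injectivity radius at $a_{t_0}^{-1}\Lambda$ is at least $\Delta^{-O(1)}$, which exceeds $q^{-\kappa}$. So the law of $ga_{t_0}^{-1}\Lambda$ has a density $\beta$ with $\|\beta\|_2^2\ll q^{\kappa(n^2-1)}\le q^{1/4}$. Let $\beta_0$ be its projection on the locally constant functions.

Let $P$ be the operator on $L^2(X_\ell)$ which averages over the rescaled sublattices of index $q$. Its adjoint $P^*$ averages over superlattices, and the law in question has density $P^*\beta$. A random superlattice of a random sublattice is the original lattice with probability $\epsilon=(q-1)/(q^n-1)$. Otherwise it is a uniform neighbor of the type defining $\mathsf T$. Thus $PP^*=\epsilon+(1-\epsilon)\mathsf T$, and
$$
\|P^*(\beta-\beta_0)\|_2^2\ll q^{-1/2}\|\beta\|_2^2\ll q^{-1/4}.
$$
Finally $P^*\beta_0$ is an invariant probability density.
\end{proof}

\subsection{A stationary process}\label{ss-process}
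Fix a finite set $S$ of primes, and suppose that $S\subset\sP_F$ for all large $q$. For $p\in S$ write $p\sO_F=\fp\fp'$, where $F_\fp=\FQ_p$. Then $\fp$ and $\fp'$ are coprime. For $d\in\FZ^S$ put
$$
p^d=\prod_{p\in S}p^{d_p},\qquad \fp^d=\prod_{p\in S}\fp^{d_p},\qquad\Lambda_d=\fp^d\Lambda,\qquad L_d=\fp^dL .
$$
Take a line of the $\FQ$-vector space $\FQ\Lambda$. There is exactly one pair $(d,\xi)$, with $d\in\FZ^S$ and $\xi$ on this line, such that
\begin{equation}\label{core}
\xi_1>0,\quad\xi\text{ is primitive in }L_d,\quad \xi\notin\fp\Lambda_d\cup\fp'\Lambda_d\ \text{ for all }p\in S .
\end{equation}
Indeed, $\Lambda\otimes\FZ_p$ is the sum of its components at $\fp$ and $\fp'$. The second component determines the power of $p$ by which $\xi$ is scaled, and the first then determines $d_p$.

\begin{defn}
The point process $\Pi_q$ on $\FZ^S\times\FR\times\{1,\ldots,K\}$ has one point $(d,\eta,i)$ for each line with position in $\sD$. Here $(d,\xi)$ is as in \eqref{core}, $\eta=R\,N(\xi)/(q\,p^d)$ and $t(\xi)\in\sC_i$. We call $d$ the \emph{site} and $i$ the \emph{color} of the point.
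\end{defn}

By \eqref{stationary}, the law of $\Pi_q$ is invariant under translation by $\FZ^S$.

For $d\ge0$, the vectors \eqref{core} are those primitive vectors of $L$ with $\xi_1>0$ which satisfy a congruence condition, and $\nu(\xi)=p^d\eta$. Thus $p^d$ is the smooth part of the norm and $\eta$ is what remains. The proportion $v$ of the primitive classes allowed by this condition satisfies
$$
\varrho v=\varrho_S\,p^{-d}\prod_{p\in S}\Big(1-\frac1p\Big),\qquad\text{where}\quad\varrho_S=\varrho\prod_{p\in S}\frac{1-p^{1-n}}{1-p^{-n}} .
$$
The sites $d\ge0$ account for all primitive vectors of $L$ except those lying in some $\fp'\Lambda$. The classes of the latter have proportion
\begin{equation}\label{lost}
1-\varrho_S/\varrho\ll1/\min S .
\end{equation}

\begin{defn}\label{subpoisson}
Let $\varrho'>0$. Let $\mathsf m$ be the measure on $\FZ^S\times\FR\times\{1,\ldots,K\}$ equal to $K^{-1}\varrho'\prod_{p\in S}(1-1/p)\,d\eta$ on each copy of $\FR$. A point process on this space is \emph{of type $(S,\varrho')$} if its law is invariant under $\FZ^S$ and
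\begin{itemize}
\item[(a)] its intensity is $\mathsf m$,
\item[(b)] its second correlation measure is at most $\mathsf m^{\otimes2}$,
\item[(c)] for every $r$, the $r$-th correlation measure of the points of any one color is at most $\mathsf m^{\otimes r}$.
\end{itemize}
\end{defn}

\begin{prop}\label{limit}
The processes $\Pi_q$ are tight, and every limit in distribution of a subsequence is of type $(S,\varrho_S)$.
\end{prop}

\begin{proof}
Invariance passes to the limit, so it is enough to consider sites $d\ge0$. We may also condition on $\Lambda$ being regular. By a \emph{window} we mean a set $\{d\}\times I\times\{i\}$, with $d\ge0$ and $I$ a bounded interval of positive length.

By Lem.~\ref{count}, the mean number of points in a window $U$ tends to $\mathsf m(U)$. By Cor.~\ref{moments}(1), the mean number of pairs of distinct points in $U\times U'$ is at most $\mathsf m(U)\mathsf m(U')+o(1)$. This gives tightness and uniform integrability of the counts, and hence (a) and (b). In particular the limit almost surely has no point at a given value of $\eta$.

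For (c), fix windows $U_1,\ldots,U_r$ of color $i$ whose intervals stay away from $0$. Fix $\ell$ so that their congruence conditions are defined mod $\ell$, and fix a regular $\Lambda$. Consider the event $G$ that \eqref{minL} holds and that no two points in $\bigcup U_j$ have positions within $(\log T)^2$ of each other. By Lem.~\ref{count}, each cube carries $O(q/R)$ vectors of $\sX$ which could give such points. By Cor.~\ref{moments}, $G$ therefore fails with probability $O((\log T)^{2n-2}/R)+o(1)=o(1)$. By Fatou's lemma it suffices to prove
\begin{equation}\label{tuples}
\EE\big[1_G\cdot\#\{r\text{-tuples of distinct points in }U_1\times\cdots\times U_r\}\big]\le\prod_j\mathsf m(U_j)+o(1).
\end{equation}

Write $U_j=\{d\}\times I\times\{i\}$. Let $\Omega_j\subset X_\ell$ consist of the lattices which have no nonzero vector of length less than $1/R$ and which have a primitive vector $x$ as follows: $x_1>0$, the position of $x$ is in the cube centered at $0$, $N(x)\in p^dI/R$, and $x$ satisfies the congruence condition of $d$. All coordinates of such an $x$ are $\asymp R^{-1/n}$. So a matrix $1+O(1/R)$ changes each of them by a factor $1+O(1/R)$.

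Thicken $\Omega_j$ and convolve with a bump function at scale $1/R$. We obtain a smooth compactly supported function $0\le\psi_j\le1$, equal to $1$ on the $1/R$-neighborhood of $\Omega_j$, with $\mathcal S(\psi_j)\ll R^{O(1)}$. By Siegel's formula, on every component of $X_\ell$,
$$
\int\psi_j\,d\mu\le(1+o(1))\,\mathsf m(U_j)\,K/R .
$$

Let $t_0$ be the center of $\sC_i$, and let $y=q^{-1/n}ga_{t_0}^{-1}L$ be as in Lem.~\ref{hecke}. Let $t$ be the center of a cube meeting $\sC_i$. Then $a_{t-t_0}^{-1}ga_{t-t_0}=1+O(q^{-\kappa/2})$. So if $G$ holds and this cube carries a point of $U_j$, then $\psi_j(a_{t-t_0}^{-1}y)=1$. On $G$ a cube carries at most one point. The left side of \eqref{tuples} is thus at most
$$
\sum_{t_1,\ldots,t_r}\EE\prod_{j=1}^r\psi_j(a_{t_j-t_0}^{-1}y),
$$
where the $t_j$ are centers of cubes meeting $\sC_i$, at mutual distance at least $\frac12(\log T)^2$. There are at most $(1+o(1))(R/K)^r$ terms. By Lem.~\ref{hecke} and \eqref{mixing}, each is at most
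$$
(1+o(1))(K/R)^r\prod_j\mathsf m(U_j)+O\big(q^{-1/8}+R^{O(1)}e^{-c_r(\log T)^2/2}\big).
$$
As $R\asymp T^{n-1}$, this proves \eqref{tuples}.
\end{proof}

\section{Entropy and independence of the cells}\label{sec-entropy}

A process of type $(S,\varrho')$ is subject to no condition on the correlations of three or more points with different colors. We show that invariance under $\FZ^S$ makes up for this, when $S$ is well chosen. This section involves no number field.

\begin{thm}\label{decoupling}
Let $\sP$ be a set of primes with $\sum_{p\in\sP}1/p=\infty$. Let $f:\FR\to[0,1]$ be continuous with compact support in $\FR\setminus\{0\}$, and let $\epsilon>0$. There is a finite set $S\subset\sP$ such that every process $\Pi$ of type $(S,\varrho')$ with $\varrho'\le\varrho$ satisfies
$$
\Big|\,\EE\prod_{(d,\eta,i)\in\Pi,\ d\ge0}\big(1-f(p^d\eta)\big)-\exp\Big(-\varrho'\int f\Big)\Big|\le\epsilon .
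$$
\end{thm}

We use a standard inequality.

\begin{lem}\label{entropy}
Let $Y$ be a discrete random variable. For each value $y$ of $Y$, let $Z_y$ be a random variable on the same space with $\EE e^{Z_y}\le1$. If $Z_Y$ is integrable, then $\EE Z_Y\le\Ent(Y)$.
\end{lem}

\begin{proof}
Let $\pi(y)$ be the probability that $Y=y$. By Jensen's inequality,
$$
\EE Z_Y-\Ent(Y)\le\log\EE\big[\pi(Y)e^{Z_Y}\big]\le\log\sum_y\pi(y)\,\EE e^{Z_y}\le0 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Thm.~\ref{decoupling}]
Let $f$ be supported in $1/B\le|x|\le B$. Let $\tau>0$ be small and put $J=\lceil\tau^{-2}\rceil$. In this proof the implied constants depend only on $B$ and $\varrho$.

\smallskip
\emph{Step 1: rounding.} Choose $0<h\le\log2$ such that $|f(x)-f(x')|\le\tau$ whenever $1\le x/x'\le e^h$. For $\eta\ne0$, let $[\eta]$ be the result of rounding $\eta$ toward $0$ to an element of $\pm e^{h\FZ}$. Put
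$$
g(d,\eta)=f(p^d[\eta])\quad\text{if }d\ge0,\qquad g(d,\eta)=0\quad\text{otherwise}.
$$
The numbers $\mathsf P(d)=p^{-d}\prod_{p\in S}(1-1/p)$ define a probability measure on $\{d\ge0\}$, under which the $d_p$ are independent. At a site $d\ge0$, both $g$ and $f(p^d\eta)$ are supported in a set of $\mathsf m$-measure $O(\mathsf P(d))$. By (a), replacing $f(p^d\eta)$ by $g(d,\eta)$ changes the expectation in the theorem by $O(\tau)$. Likewise $\int g\,d\mathsf m=\varrho'\int f+O(\tau)$.

For $\alpha>0$, let $Y_d(\alpha)$ list the number of points at the site $d$ with $[\eta]=v$, for all $v\in\pm e^{h\FZ}$ with $|v|\le\alpha$. The number belonging to $v$ has mean at most $\varrho|v|$. A nonnegative integer random variable with mean at most $x$ has entropy at most $\phi(x)=(1+x)\log(1+x)-x\log x$. Hence
$$
\Ent(Y_d(\alpha))\le\mathcal H(\alpha):=\sum_{|v|\le\alpha}\phi(\varrho|v|).
$$
The function $\mathcal H$ does not depend on $S$ or $\Pi$, and $\mathcal H(\alpha)\to0$ as $\alpha\to0$.

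\smallskip
\emph{Step 2: choice of $S$.} Put $\alpha_1=B$. For $j=1,\ldots,J$ make the following choices in turn.
\begin{itemize}
\item A finite set $S_j\subset\sP$, disjoint from the earlier ones, of primes larger than $B/\alpha_j$, with $\tau\le\sum_{p\in S_j}1/p\le2\tau$.
\item A number $Q_j>1/(B\alpha_j)$ such that $\prod_{p\in S_1\cup\cdots\cup S_j}p^{d_p}>Q_j$ has $\mathsf P$-probability at most $\tau/J$. This does not depend on the later sets. Put $\beta_j=1/(BQ_j)$ and $M_j=B/\beta_j$.
\item A number $0<\alpha_{j+1}<\beta_j$ with $KM_j\mathcal H(\alpha_{j+1})\le\tau^2/J$.
\end{itemize}
Let $S=S_1\cup\cdots\cup S_J$. The \emph{$j$-th band} is the set where $\beta_j\le|[\eta]|\le\alpha_j$. The bands are disjoint. Let $\mu_j$ be the integral of $g\,d\mathsf m$ over the $j$-th band.

Call $d\ge0$ \emph{typical} if $d\ne0$ and none of the $J$ events in the second item occurs. The other $d$ have probability at most $e^{-J\tau}+\tau\le2\tau$. Let $d$ be typical, and let $j$ be the largest index such that $d$ is nonzero on $S_j$. Then $B/\alpha_j\le p^d\le Q_j$, so $g(d,\cdot)$ is supported in the $j$-th band. The probability that $d$ is nonzero on a given $S_j$ is at most $2\tau$. Therefore
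\begin{equation}\label{mu}
\mu_j=O(\tau),\qquad\sum_j\mu_j=\int g\,d\mathsf m+O(\tau).
\end{equation}

Let $X_j$ be the sum of $g$ over the points of $\Pi$ in the $j$-th band. Let $G_j$ be the product of $1-g$ over the points in the bands $j+1,\ldots,J$. Then $G_J=1$, and the expectation in the theorem is $\EE G_0+O(\tau)$.

\smallskip
\emph{Step 3: a band is not predicted by the later bands.} We claim that
\begin{equation}\label{claim}
\big|\EE[X_jG_j]-\mu_j\,\EE G_j\big|\le\tau\mu_j+\tau/J .
\end{equation}
Fix a color, and let $X$ be its contribution to $X_j$. For $b\in\FZ^S$, define $X(b)$ and $G_j(b)$ by using $g(d-b,\eta)$ in place of $g(d,\eta)$. Let $\sB\subset\FZ^S$ be a large cubical box.

For a nonrandom $y\in[0,1]^{\sB}$, we have $\sum_by(b)X(b)=\sum_\Pi u_y$. Here $u_y$ equals $\sum_by(b)g(d-b,\eta)$ on our band and color, and vanishes elsewhere. In the $j$-th band, $g(d-b,\eta)\ne0$ forces the positive integer $p^{d-b}$ to be at most $M_j$. Thus
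$$
0\le u_y\le M_j,\qquad\int u_y\,d\mathsf m=\frac{\mu_j}K\sum_by(b).
$$
Put $\lambda=\tau/M_j$. Expanding the product $\prod_\Pi(1+(e^{\lambda u_y}-1))$ and using (c), we get
$$
\EE\exp\Big(\lambda\sum_\Pi u_y\Big)\le\exp\int(e^{\lambda u_y}-1)\,d\mathsf m\le\exp\Big(\lambda(1+\tau)\int u_y\,d\mathsf m\Big).
$$
So Lem.~\ref{entropy} applies to
$$
Z_y=\lambda\sum_{b\in\sB}y(b)\Big(X(b)-(1+\tau)\frac{\mu_j}K\Big),\qquad Y=(G_j(b))_{b\in\sB}.
$$
The variable $G_j(b)$ is a function of the $Y_d(\alpha_{j+1})$ with $d\ge b$ and $p^{d-b}\le M_J$. Hence $\Ent(Y)\le(1+o(1))|\sB|\,\mathcal H(\alpha_{j+1})$ as $\sB$ grows. We divide by $\lambda|\sB|$, use invariance, and let $\sB$ grow. This gives
$$
\EE[XG_j]\le(1+\tau)\frac{\mu_j}K\,\EE G_j+\frac{M_j\mathcal H(\alpha_{j+1})}\tau .
$$
Summing over the colors gives the upper bound in \eqref{claim}. The same argument applies to $1-G_j$. Since $\EE X_j=\mu_j$, it gives the lower bound.

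\smallskip
\emph{Step 4: conclusion.} The product of $1-g$ over the $j$-th band differs from $1-X_j$ by at most the sum of $g(x)g(x')$ over pairs of distinct points $x,x'$ in that band. By (b), this sum has mean at most $\mu_j^2$. By \eqref{mu} and \eqref{claim},
$$
\EE G_{j-1}=(1-\mu_j)\,\EE G_j+O(\tau\mu_j+\tau/J).
$$
It follows that
$$
\EE G_0=\prod_j(1-\mu_j)+O(\tau)=\exp\Big(-\varrho'\int f\Big)+O(\tau).
$$
Taking $\tau$ small enough proves the theorem.
\end{proof}

\section{Distribution of partial zeta values}\label{sec-dist}

\begin{thm}\label{poisson}
Let $\xi$ run over the primitive vectors of $L$ with $\xi_1>0$ and $t(\xi)\in\sD$. The numbers $R\,N(\xi)/q$ converge in distribution to a Poisson process on $\FR$ of intensity $\varrho$.
\end{thm}

\begin{proof}
It suffices to prove this along some subsequence of any given subsequence. By a diagonal argument, we may assume that each prime eventually stays inside $\sP_F$ or eventually stays outside it. By (H3), the set $\sP$ of primes of the first kind satisfies $\sum1/p=\infty$.

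Take $f$ and $\epsilon$ as in Thm.~\ref{decoupling}, and apply that theorem to the primes of $\sP$ larger than $1/\epsilon$. Let $S$ be the resulting set. By \eqref{lost} and Cor.~\ref{moments}(2),
$$
\EE\prod_\xi\big(1-f(\nu(\xi))\big)=\EE\prod_{(d,\eta,i)\in\Pi_q,\ d\ge0}\big(1-f(p^d\eta)\big)+O(\epsilon)+o(1).
$$
By Cor.~\ref{moments}(2) again, the sites with some $d_p>m$ contribute $O(|S|\,2^{-m})+o(1)$. By (a) the same bound holds in the limit. So we may pass to the limit on the right along any subsequence on which $\Pi_q$ converges. By Prop.~\ref{limit}, Thm.~\ref{decoupling} and \eqref{lost}, every limit point of the left side is $\exp(-\varrho\int f)+O(\epsilon)$.

As $\epsilon$ is arbitrary, the Laplace functionals on $\FR\setminus\{0\}$ converge to that of the Poisson process. For regular $\Lambda$ the mean number of points in $[-x,x]$ tends to $2\varrho x$. Hence the convergence holds on $\FR$.
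\end{proof}

It remains to show that the larger norms do not contribute.

\begin{prop}\label{tail}
Suppose $N(u)^k=1$ on $E$. Then
$$
\frac{Z_k(L,k)}{R^k}-\zeta(nk)\sum_{\xi\in\sX\cap L,\ |\nu(\xi)|\le\lambda}\nu(\xi)^{-k}
$$
tends to $0$ in probability when first $q\to\infty$ and then $\lambda\to\infty$.
\end{prop}

\begin{proof}
We may assume that $\Lambda$ is regular. Suppose first that \eqref{minL} holds, and put $L'=q^{-1/n}L$. For every $t\in V$, the successive minima of $a_t^{-1}L'$ and of its dual lie between $R^{-O(1)}$ and $R^{O(1)}$. So in both $L'$ and $L'^\vee$, nonzero vectors have $|N|\ge R^{-O(1)}$. Counting cube by cube, each of these lattices has at most $R^{O(1)}x$ orbits of nonzero vectors with $|N|\le x$, for every $x>0$.

If $k\ge2$, the vectors of $L'$ with $|N|>\Delta$ therefore contribute $O(R^{O(1)}/\Delta)$ to $Z_k(L,k)$.

If $k=1$, the function $Z_1(L,s)$ is entire. By the bound just obtained, the functional equation and the Phragm\'en--Lindel\"of principle, it is $O(R^{O(1)}(1+|s|)^{O(1)})$ for $-1\le\operatorname{Re}s\le2$. Put $Y=\Delta^{1/2}$. We move the integral of $Z_1(L,1+s)\Gamma(s)Y^s$ from $\operatorname{Re}s=1$ to $\operatorname{Re}s=-1/2$, and obtain
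$$
Z_1(L,1)=\sum_{0\ne x\in L'/E}\frac{e^{-|Nx|/Y}}{Nx}+O\big(R^{O(1)}Y^{-1/2}\big).
$$
The terms with $|Nx|>\Delta$ are again negligible.

In both cases we collect the multiples of each primitive vector. By Cor.~\ref{moments}(3), with probability $1-o(1)$ we get
$$
\frac{Z_k(L,k)}{R^k}=\sum_{\xi\in\sX\cap L}\nu(\xi)^{-k}\,\Theta_k\Big(\frac{|\nu(\xi)|}{RY}\Big)+o(1).
$$
Here $\Theta_1(y)=\sum_{m\ge1}m^{-n}e^{-m^ny}$, and $\Theta_k$ is the constant $\zeta(nk)$ for $k\ge2$. For $|\nu|\le\lambda$ the factor $\Theta_k$ is $\zeta(nk)+o(1)$. The sum of $|\nu|^{-k}$ over this range is tight by Thm.~\ref{poisson}.

Let $\lambda\ge1$. On $\lambda<|\nu|\le R\Delta$ the summand is a function of $\nu$ with bounded supremum norm and variation. It is odd if $k$ is odd. By Cor.~\ref{moments}(2), this range has mean $O(1/\lambda)+o(1)$ and variance $O(1/\lambda)+o(1)$. Chebyshev's inequality finishes the proof.
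\end{proof}

\begin{proof}[Proof of Thm.~\ref{main} and Cor.~\ref{cauchy}]
By Prop.~\ref{fe} and Lem.~\ref{model}, we have to find the joint limit law of the $Z_k(L,k)/R^k$. For fixed $\lambda$, the truncated sums in Prop.~\ref{tail} converge jointly to $\sum_{|\nu_j|\le\lambda}\nu_j^{-k}$, by Thm.~\ref{poisson} and the continuous mapping theorem. As $\lambda\to\infty$ these converge almost surely: absolutely if $k\ge2$, and as a sum of independent centered terms with summable variances if $k=1$. Prop.~\ref{tail} now gives the convergence in the theorem.

A union of $m$ independent copies of $\{\nu_j\}$ has the law of $\{\nu_j/m\}$. So the limit is stable of index $1/k$.

For $k=1$, the characteristic function of $\sum\nu_j^{-1}$ is
$$
\exp\Big(\varrho\int_\FR\big(\cos(u/\nu)-1\big)\,d\nu\Big)=e^{-\pi\varrho|u|}.
$$
Since $R^+=wR/2$, the limit of $\zeta(A,0)/R^+$ is the Cauchy law of scale $2(2\pi)^{-n}\zeta(n)\pi\varrho=1/(2\pi^{n-1})$.
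\end{proof}

\section{Examples}\label{sec-examples}

\subsection{Fields with explicit units}
Polynomials of the shape $f_a$ were used by Cassels (\cite{Cassels}) and Shapira (\cite{Shapira}) to construct fields with small regulator.

\begin{lem}\label{cassels}
The field $F_a$ is totally real of degree $n$, and $(F_a,q)$ satisfies (H1) with $C$ depending only on $n$. If $a\in\sA_q$, it satisfies (H2). If $n$ is even and $q\equiv3\pmod4$, all units of $\sO$ have norm $1$.
\end{lem}

\begin{proof}
Put $b_i=qa_i$. Suppose $f_a=gh$ with $g,h\in\FZ[x]$ monic of degree less than $n$. Then $g(b_i)h(b_i)=-1$, so $g+h$ has $n$ zeros. Hence $g=-h$, which is impossible.

The polynomial $f_a$ changes sign on each $[b_i-1,b_i+1]$. So a root $\theta$ has real conjugates $\theta_i$ with $|\theta_i-b_i|<1$. In particular $D_F\le\operatorname{disc}f_a\le q^{O(1)}$.

The $\theta-b_j$ are units with product $1$. The matrix $(\log|\theta_i-b_j|)$ has entries $O(T)$, positive entries off the diagonal, and column sums $0$. By diagonal dominance it has rank $n-1$. Therefore the units
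$$
\frac{\theta-b_j}{\theta-b_n}=1+q\,\frac{a_n-a_j}{\theta-b_n}\qquad(1\le j<n)
$$
are independent. They lie in $\sO$, so $R\ll T^{n-1}$.

If $p\sO_F=\fa^j$, then $f_a$ mod $p$ is the $j$-th power of the characteristic polynomial of $\theta$ on $\sO_F/\fa$. This gives (H2). Finally, the norm of an element of $\sO$ is an $n$-th power mod $q$, and $-1$ is not a square mod $q$ when $q\equiv3\pmod4$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{family}]
Let $a$ be uniform in $\{1,\ldots,q\}^n$. Its entries are distinct with probability $1-O(1/q)$.

We first bound $|\sA_q|$ from below. Let $\delta_p$ be the proportion of $b\in\FF_p^n$ for which $\prod(x-b_i)-1$ is a proper power. There are $O(p^{n-2})$ monic proper powers of degree $n$, and each comes from at most $n!$ vectors $b$. So $\delta_p=O(p^{-2})$. Also $\delta_p<1$, because $x^n-1$ is separable if $p\nmid n$ and $x^{n-1}(x-1)-1$ is separable if $p\mid n$. For fixed $P$, the conditions at $p\le P$ hold with probability tending to $\prod_{p\le P}(1-\delta_p)$. This product is bounded below by a positive number independent of $P$. A condition at some $P<p<q$ fails with probability $O(1/P)$. Hence $|\sA_q|\gg q^n$.

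Next we check (H3). For $p\le q^{1/3}$, let $\chi_p$ be the indicator function of the event that $f_a$ has a simple root mod $p$. By Hensel's lemma this implies $p\in\sP_F$. In terms of $z_i=x-b_i$, a simple root $x$ is a solution of $\prod z_i=1$ and $\sum z_i^{-1}\ne0$. There are $p^n+O(p^{n-1})$ such pairs $(x,b)$, and each $b$ has at most $n$ roots. Thus
$$
\EE\chi_p\ge\frac1n-O\Big(\frac1p\Big),\qquad\operatorname{Cov}(\chi_p,\chi_{p'})=O\Big(\frac{pp'}q\Big)\quad(p\ne p').
$$
By Chebyshev's inequality, with probability $1-o(1)$ we have $\chi_p=1$ for $\gg q^{1/3}/T$ primes in $[q^{1/4},q^{1/3}]$.

Put $y_j=\exp(e^j)$. If $y_j\le q^{1/3}$, then $\sum_{p\le y_j}\chi_p/p$ has mean at least $j/n-O(1)$ and variance $O(1)$. So it exceeds $j/(2n)$ with probability $1-O(j^{-2})$. Let $\sA_q(J)$ consist of the $a\in\sA_q$ for which this happens for all $j\ge J$ with $y_j\le q^{1/3}$, and for which the conclusion of the previous paragraph holds. Then $|\sA_q\setminus\sA_q(J)|\ll(1/J+o(1))q^n$.

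For fixed $J$, every sequence $a(q)\in\sA_q(J)$ is admissible by Lem.~\ref{cassels}. So the convergence in Thm.~\ref{main} is uniform on $\sA_q(J)$, in any metric for convergence in distribution. Letting $J$ tend to infinity slowly enough with $q$ proves the theorem.
\end{proof}

\subsection{Cubic orders at $s=-1$}
Let $n=3$ and $k=2$. The constant in Thm.~\ref{main} is $-\zeta(6)/(2\pi)^6=-1/60480$. The sum $\sum\nu_j^{-2}$ has Laplace transform $\exp(-2\varrho\sqrt{\pi u})$. So it has the law of $2\pi\varrho^2/G^2$, where $G$ is a standard Gaussian variable. With $\varrho=2/\zeta(3)$ we get
$$
\frac{\zeta(A,-1)}{wR^2\sqrt D}\ \longrightarrow\ -\frac{\pi}{7560\,\zeta(3)^2\,G^2}.
$$

\subsection{Quartic orders at $s=0$}
Let $n=4$ and $q\equiv3\pmod4$, and take $a$ as in Thm.~\ref{family}. Then $\zeta(A,0)/R^+$ tends to the Cauchy law of scale $1/(2\pi^3)$. Thus, for asymptotically one half of the classes, the signature defect $16\,\zeta(A,0)$ exceeds $8R^+/\pi^3$ in absolute value.

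\appendix
\section{Proportional vectors modulo a prime}

Here we prove the inverse theorem used in Prop.~\ref{pairs}. Let $n\ge3$, let $q$ be a large prime, and keep $\Delta=q^\delta$ and $H=\lceil q^{1/n}\Delta^2\rceil$, with $\delta$ small in terms of $n$. By the \emph{box} we mean $\FZ^n\cap[-H,H]^n$. The exponents in $\Delta^{O(1)}$ depend only on $n$.

\begin{prop}\label{inverse}
Let $\gamma\in\GL_n(\FF_q)$. Suppose there are at least $q/\Delta$ pairs $(x,y)$ of primitive vectors in the box such that $y$ is proportional to $\gamma x$ mod $q$. Then some nonzero scalar multiple of $\gamma$ is the reduction of an integer matrix with entries at most $\Delta^{O(1)}$ in absolute value.
\end{prop}

\begin{proof}
Since $2H^2<q$, two independent vectors of the box remain independent mod $q$. So in our pairs $x$ and $y$ determine each other up to sign. Let $\sA$ be the set of the $x$ which occur, and put $\alpha=|\sA|/H^n\ge\Delta^{-O(1)}$. For each $x\in\sA$ choose a partner
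$$
y(x)\equiv\lambda(x)\gamma x\pmod q,\qquad\lambda(x)\in\FF_q^\times .
$$

\emph{Step 1: many planes go to planes.} Take an integer $W=\Delta^{O(1)}$ with $\alpha W^2\ge\Delta^7$, and put $U=\lceil H/W\rceil$. Choose $u$ and $v$ independently and uniformly in $\FZ^n\cap[-U,U]^n$. For coprime $a,b\in[W,2W]$ and an integer $z$ with $|z|\le H$, the equation $au_1+bv_1=z$ has $\gg U/W$ solutions in $[-U,U]^2$. So $au+bv$ equals a given vector of the box with probability $\gg H^{-n}$.

The mean number of coprime pairs $(a,b)$ with $au+bv\in\sA$ is therefore $\gg\alpha W^2$. This number is always $O(W^2)$, so it is $\gg\alpha W^2$ with probability $\gg\alpha$. We may also require $u$ and $v$ to be linearly independent, since this fails with probability $O(1/U)$.

For such $(u,v)$ we have $\gg\Delta^7$ pairwise independent vectors $x\in\sA$ in one plane. Their partners $y(x)$ are pairwise independent and lie in one plane mod $q$. We claim that they lie in one plane over $\FQ$. If $n\ge4$, their $3\times3$ minors are multiples of $q$ and are $O(H^3)=o(q)$, so they vanish. If $n=3$, they lie in a sublattice of index $q$. Were three of them independent, this sublattice would have only $O(H^3/q)=O(\Delta^6)$ vectors in the box. This proves the claim.

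\smallskip
\emph{Step 2: one value of $\lambda$ is popular.} For each of these $(u,v)$ pick three of the vectors, say $x_1,x_2,x_3$, and write $y_i=y(x_i)$. The pair $(u,v)$ is determined by $(x_1,x_2)$ and four coefficients in $[W,2W]$. So we get at least $H^{2n}\Delta^{-O(1)}$ different pairs $(x_1,x_2)$. We keep one $x_3$ for each.

By Schmidt \cite{Schmidt}, $\FZ^n$ has $O(X^n)$ primitive sublattices of rank $2$ and covolume at most $X$. One of covolume $X$ which contains two independent vectors of the box has $O(H^2/X)$ vectors in the box. Summing over dyadic ranges, we find that $O(H^{2n}Z^{2-n})$ independent pairs in the box lie in a primitive sublattice of rank $2$ and covolume at most $H^2/Z$. Take $Z=\Delta^{O(1)}$ large enough. Then for at least half of our pairs, the primitive sublattice of rank $2$ containing $y_1,y_2,y_3$ has covolume greater than $H^2/Z$.

For these pairs Cramer's rule gives integer relations
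$$
\sum_{i=1}^3r_ix_i=0,\qquad\sum_{i=1}^3s_iy_i=0,\qquad0<|r_i|\ll W^2,\quad0<|s_i|\ll Z .
$$
The relation among the $x_i$ mod $q$ is unique up to a scalar. Hence $\lambda(x_2)/\lambda(x_1)\equiv r_2s_1/(r_1s_2)$, and this takes only $\Delta^{O(1)}$ values. Fixing $x_1$ and the ratio, we find $\lambda\in\FF_q^\times$ such that
$$
\sA_\lambda=\{x\in\sA\ |\ \lambda(x)=\lambda\}
$$
has at least $H^n\Delta^{-O(1)}$ elements.

\smallskip
\emph{Step 3: the matrix.} Let $e_j$ be a standard basis vector. Some line parallel to $e_j$ contains at least $H\Delta^{-O(1)}$ points of $\sA_\lambda$. Let $x$ and $x+m_je_j$ be the two closest, and let $x+m_j'e_j$ be the one farthest from $x$. Then $1\le m_j\le\Delta^{O(1)}$ and $|m_j'|\ge H\Delta^{-O(1)}$. Put
$$
z_j=y(x+m_je_j)-y(x),\qquad z_j'=y(x+m_j'e_j)-y(x).
$$
We have $z_j\equiv m_j\lambda\gamma e_j$ and $z_j'\equiv m_j'\lambda\gamma e_j$, so $m_j'z_j\equiv m_jz_j'\pmod q$. Both sides are $O(H^2)=o(q)$, so they are equal. Hence $z_j$ has entries at most $\Delta^{O(1)}$ in absolute value. With $m=m_1\cdots m_n$, the matrix with columns $(m/m_j)z_j$ reduces to $m\lambda\gamma$, and $q\nmid m$.
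\end{proof}

\end{document}
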